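\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\la}{\lambda}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\newtheorem*{ta}{Theorem A}
\newtheorem*{ca}{Corollary A$_1$}
\newtheorem{te}{Theorem}[section]
\newtheorem{pr}{Proposition}[section]
\newtheorem{lm}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{de}{Definition}[section]

\begin{document}

\title{Deformations in the large of the Hopf flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the deformation class of the Hopf flow on $S^{2n-1}$ among
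transversely holomorphic flows, for every $n\geq 2$. It consists exactly of
the flows cut on the sphere by holomorphic vector fields which point out of
the ball. This was known for small deformations by work of Haefliger, and on
$S^3$ by work of Brunella and Ghys. No transverse metric and no bound on the
periods of the orbits is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed, connected manifold of dimension $2n-1$, $n\geq 2$. A
\emph{transversely holomorphic flow} $\F$ on $M$ is a foliation of dimension
one given by local submersions $\zeta$ to $\CC^{n-1}$ whose transition maps are
holomorphic. A \emph{holomorphic family} $\{\F_t\}$ over a complex manifold is
given by smooth families of submersions $\zeta_t$, holomorphic in $t$, whose
transition maps are holomorphic in $(\zeta,t)$ (cf. \cite{GHS}). Two flows are
\emph{deformation equivalent} if they are joined by a finite chain of such
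families over connected bases.

The aim of this paper is to find all flows which are deformation equivalent to
the Hopf flow, that is, to the fibration $S^{2n-1}\to\CC\PP^{n-1}$.

\begin{de}\label{type}
Let $\xi$ be a holomorphic vector field near the closed unit ball of $\CC^n$
whose real part points strictly outward along $S^{2n-1}$. The complex orbits
of $\xi$ cut a transversely holomorphic flow on the sphere. A flow isomorphic
to one of these is said to be of \emph{Poincar\'e type}.
\end{de}

Haefliger \cite{Ha} proved that small deformations of a flow of Poincar\'e
type are again of Poincar\'e type. (See also \cite{Ab}.) For $n=2$, the
classification of Brunella and Ghys \cite{Br}, \cite{Gh} shows that $S^3$
carries no other transversely holomorphic flow. For $n\geq 3$ there are
others, for instance on Brieskorn spheres, and the question is whether a
deformation can leave the Poincar\'e class. The only global result known to us
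concerns families of circle bundles, where the question amounts to Siu's
theorem that $\CC\PP^{n-1}$ is nondeformable \cite{Siu}. We prove:

\begin{ta}
Let $\{\F_t\}_{t\in B}$ be a holomorphic family of transversely holomorphic
flows on $S^{2n-1}$, $n\geq 2$, over a connected complex manifold $B$. If one
member is of Poincar\'e type, then all members are.
\end{ta}

The vector fields of Definition \ref{type} form an open convex set which
contains the radial field. Hence:

\begin{ca}
A transversely holomorphic flow is deformation equivalent to the Hopf flow if
and only if it is of Poincar\'e type. In particular, every such flow has a
closed orbit.
\end{ca}

We must show that a limit of flows of Poincar\'e type is of that type. The main
difficulty is that the limit does not come with an ambient complex manifold.
Complexification of transversely holomorphic foliations is obstructed in
general \cite{HS}, and the periods of closed orbits might tend to infinity, as
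they do in Sullivan's example \cite{Su}.

In \S 2 we attach to a flow a foliated manifold $M\times\CC$, whose leaf space
is $\CC^n-\{0\}$ in the Poincar\'e case. In \S 3 we show that the limits of
polynomials give $n$ independent functions on it. Their orders of vanishing,
studied in \S 4, control the recurrence of the limit flow. We deduce in \S 5
that the leaf space is a complex manifold, and we identify it with
$\CC^n-\{0\}$ in \S 6. Limits of vector fields are used in a similar spirit by
Siu \cite{Siu} and Hwang \cite{Hw}. The use of a vector field of lowest weight
in \S 6 comes from the characterization of projective space by Mori--Sumihiro
\cite{MS} and Wahl \cite{Wa}.

\section{Timed flows and their cones}

\subsection{Poincar\'e fields}\label{fields}
For $\mu\in\CC^n$ put $E_\mu=\sum\mu_jz_j\partial/\partial z_j$. A vector
$\la$ lies in the \emph{Poincar\'e domain} if the convex hull of
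$\la_1,\ldots,\la_n$ does not contain $0$. A \emph{Poincar\'e field} is a
vector field on $\CC^n$ which, after an automorphism of $\CC^n$, has the normal
form $\xi=E_\la+N$. Here $\la$ is in the Poincar\'e domain, and $N$ is a
polynomial field with nilpotent linear part which commutes with $E_\la$. We
recall some standard facts (cf. \cite{Ar}, \cite{Ha}).

In normal form, the $j$-th component of $\exp(\tau\xi)z$ is $e^{\la_j\tau}$
times a polynomial in $(\tau,z)$. If all $\re\la_j>0$, a linear change of
coordinates makes $N$ so small that $\xi$ satisfies Definition \ref{type}, and
then the sphere meets each nonzero real orbit once. Conversely, the backward
flow of a field as in Definition \ref{type} contracts the ball to a point. By
the Poincar\'e--Dulac theorem, such a field is conjugate on the closed ball to a
Poincar\'e field. Finally, let $w$ be a vector of positive integers. A field
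which commutes with $E_w$ and has eigenvalues in the Poincar\'e domain is a
Poincar\'e field, by the Jordan decomposition in the algebraic group of
automorphisms preserving $E_w$.

We use Haefliger's versal family in the following form.

\begin{te}[\cite{Ha}]\label{haef}
Let $\xi$ be in normal form and satisfy Definition \ref{type}. Every germ of
holomorphic family through the flow of $\xi$ is isomorphic to the family cut on
the sphere by polynomial fields $\xi_t$, holomorphic in $t$, with $\xi_0=\xi$.
\end{te}

\subsection{The cone of a timed flow}
A \emph{timed flow} is a flow with an atlas of pairs $(\zeta,b)$, where $b$ is
a smooth complex function and the transitions are
$$\zeta'=g(\zeta),\qquad b'=b+h(\zeta),\qquad g,h\ \text{holomorphic}.$$
On $S^{2n-1}$ every flow has a \emph{canonical time}. Indeed, the line bundle
spanned by $d\zeta=d\zeta_1\wedge\cdots\wedge d\zeta_{n-1}$ has a nowhere zero
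section $\Omega$, and we define $b$ by $\Omega=e^b\,d\zeta$. Another choice of
$\Omega$ adds a global function to $b$. In a holomorphic family, $\Omega_t$ can
be chosen holomorphic in $t$, locally on the base.

The \emph{cone} of a timed flow is $P=M\times\CC$, with the foliation of
dimension one defined by the charts
$$(x,\tau)\mapsto(\zeta(x),\tau+b(x))\in\CC^n.$$
Adding a global function to $b$ gives an isomorphic cone. A function, form or
transverse vector field on $P$ will be called \emph{holomorphic} (or
meromorphic) if it comes from such an object in each chart. Translation in
$\tau$ generates a nowhere zero holomorphic field, denoted by $\xi$. A
holomorphic field commuting with $\xi$ has real lifts to $P$ which are
invariant under translation. These lifts are complete and send leaves to leaves.

Fix a vector field $X$ spanning $\F$. The leaves of $P$ are the orbits of a
lift $\hat X$ of $X$, with $d\tau(\hat X)=-Xb$. We write $(x(T),\tau(x,T))$ for
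the orbit of $(x,0)$, and call $\tau(x,T)$ the \emph{displacement}.

\begin{de}
A timed flow is \emph{standard} if there is a holomorphic map $\Pi$ of $P$ onto
$\CC^n-\{0\}$, locally biholomorphic in the charts, which sends $\xi$ to a
Poincar\'e field and each fiber of which is a single noncompact leaf.

It is \emph{monotone} on a compact invariant set $K\subset M$ if, for some
$T>0$, the function $\im\tau(\cdot,T)$ is positive on $K$ or negative on $K$.
\end{de}

Monotonicity is an open condition. It holds exactly when
$\im\int d\tau(\hat X)\,d\nu$ has one strict sign for all ergodic measures
$\nu$ on $K$ (cf. \cite{Sc}). If it holds on $M$, averaging over $[0,T]$ gives a
function to add to $b$ so that $\im d\tau(\hat X)$ never vanishes. Then
$M\times\RR$ meets every leaf once and transversally, so it is a complex
manifold.

\begin{lm}\label{std}
A flow of Poincar\'e type with its canonical time is standard, with
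$\sum\la_j=1$. Conversely, a standard timed flow is of Poincar\'e type, and it
is monotone if all $\re\la_j>0$.
\end{lm}

\begin{proof}
Realize $M$ as a cross-section of the real flow of a field $\xi$ in normal
form. In local coordinates with $\xi=\partial/\partial\eta$, take $b=\eta$. This
timed flow is monotone, and $\Pi(x,\tau)=\exp(\tau\xi)x$ is bijective on
$M\times\RR$. So it is standard. The divergence of $\xi$ is $\sum\la_j$. Hence
$\Omega=\iota_\xi dz$ gives the canonical time $(\sum\la_j)\eta$, which replaces
$\xi$ by $\xi/\sum\la_j$.

Conversely, multiply the time by a constant so that all $\re\la_j>0$. The map
$\Pi$ is a principal $\RR$-bundle for the flow of $\hat X$. Therefore
$|\tau(x,T)|\to\infty$ uniformly in $x$. If $\exp(\tau\xi)$ sends a point of the
compact set $\Pi(M\times\{0\})$ into this set, then
$|\re\tau|\leq C(1+|\im\tau|)$, by the form of $\exp(\pm\tau\xi)$. Thus
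$|\im\tau(x,T)|\to\infty$ uniformly, and the sign is constant since $M$ is
connected. So the flow is monotone. After changing $b$, the map $\Pi$ embeds $M$
as a cross-section of the real flow, and we slide it along that flow onto the
sphere.
\end{proof}

The normalized eigenvalues are invariants of a flow of Poincar\'e type, because
the leaf space of $P$ and the field $\xi$ are.

\subsection{Perturbation by a commuting field}
Let $U$ be a small holomorphic field on $P$ commuting with $\xi$. In each chart
choose coordinates $(\zeta',\eta')$, close to the given ones, in which
$\xi+U=\partial/\partial\eta'$. Their restrictions to $M\times\{0\}$ define a
timed flow $\F'$, the \emph{perturbation} of $\F$ by $U$. The field $U$ is also
defined on the cone $P'$ of $\F'$, and $\F$ is the perturbation of $\F'$ by
$-U$. Here and in the next lemma, the required smallness is uniform along a
sequence of timed flows whose charts converge.

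\begin{lm}\label{pert}
If $\F$ is standard, $U$ is small and $\Pi_*(\xi+U)$ is a Poincar\'e field, then
$\F'$ is standard.
\end{lm}

\begin{proof}
Put $\Pi'(x,\tau)=\exp(\tau\Pi_*(\xi+U))\Pi(x,0)$. We must show that each fiber
of $\Pi'$ is one noncompact leaf. Choose real lifts $Y_a$ of $aU$, invariant under
translation and $\RR$-linear in $a\in\CC$, with $|d\tau(Y_a)|\leq|a|/4$.
Starting at $p\in P$, move with the translation velocity $-\tau$ plus the
velocity $-Y_\tau$, where $\tau$ is the current second coordinate. Then
$|\tau(u)|\leq e^{-3u/4}|\tau(0)|$, so the path converges to a point $(x',0)$.
Put
$$r(p)=(x',\tau')\in P',\qquad \tau'=\int_0^\infty\tau(u)\,du.$$
The map $r$ is continuous and fixes $M\times\{0\}$. It satisfies $\Pi'r=\Pi$ and
$|\tau'-\tau(0)|\leq|\tau(0)|/3$. In the same way we get $r':P'\to P$ with
$\Pi r'=\Pi'$.

For $q=(x,\tau)\in P'$, the points $q$ and $rr'(q)$ lie on one leaf. To see
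this, translate $rr'(x,u\tau)$ by $-u\tau$, for $0\leq u\leq1$. The result is a
path which starts at $(x,0)$ and stays in a fiber of $\Pi'$, hence in a leaf. It
follows that the fiber of $\Pi'$ over a point $z$ is the single leaf containing
the connected set $r(\Pi^{-1}(z))$. This set is unbounded.
\end{proof}

\section{The limit algebra}

Let $\{\F_t\}$ be a holomorphic family on $M=S^{2n-1}$ over a small disc, with
its canonical time. Let $t_k\to0$, $t_k\neq0$, be such that $\F_k=\F_{t_k}$ is
of Poincar\'e type. Denote by $\Pi_k$ the corresponding maps, with fields
$\xi_k=E_{\la^k}+N_k$ in normal form. Objects without the index $k$ refer to
$\F=\F_0$. We pass to subsequences freely.

\subsection{The eigenvalues}
For a constant matrix $C$ and a vector function $f$ on $M$, the components of
$e^{\tau C}f(x)$ are holomorphic on the cone of $\F_t$ if and only if
\begin{equation}\label{op}
df\wedge\Omega_t-Cf\,d\Omega_t=0.
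\end{equation}
This operator has injective symbol, so it has finite dimensional kernel and
closed range on Sobolev spaces. It is holomorphic in $(t,C)$. By the usual
reduction to the kernel, the parameters for which it is not injective form an
analytic set. Moreover, along a disc in the parameter space there are
holomorphic families of solutions which span the kernel on a punctured
neighborhood of the center.

\begin{lm}\label{eig}
The numbers $|\la^k_j|$ are bounded away from $0$. If $\la^k\to\la$, then $\la$
lies in the Poincar\'e domain. In that case, after a base change $t\mapsto t^e$
and along a subsequence, $\la^k=\la(t_k)$ for a holomorphic map $\la(t)$.
\end{lm}

\begin{proof}
Let $\Sigma$ be the analytic set of $(t,s)$ for which \eqref{op} has a nonzero
solution with $C=s$. A holomorphic function on the cone of $\F_k$ descends to
$\CC^n-\{0\}$ and extends to $\CC^n$. So the fiber of $\Sigma$ over $t_k$ is
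$\{\pair{I}{\la^k}\mid I\in\NN^n\}$. Thus $\dim\Sigma\leq1$, and for each $r$
the number of points of this fiber in the disc $|s|\leq r$ is bounded as
$k\to\infty$. Considering the multiples of $\la^k_j$ gives the first assertion.

Suppose that $\sum a_j\la_j=0$ with $a_j\geq0$ not all zero, and put
$I_l=(\lfloor la_j\rfloor)_j$. The numbers $\pair{I_l}{\la}$ are bounded. The
sequence $I_l$ is increasing and $\la^k$ lies in the Poincar\'e domain, so
distinct $I_l$ give distinct numbers $\pair{I_l}{\la^k}$. This contradicts the
bound. The last assertion follows by parametrizing the branches of $\Sigma$ at
the points $(0,\la_j)$.
\end{proof}

From now on, until the proof of Theorem A, we assume that $\la^k\to\la$. We
multiply the time by a constant so that all $\re\la_j>0$. Let
$\fa\subset\CC^n$ be the smallest subspace defined over $\QQ$ which contains
$\la$. It contains $\re\la$, hence a vector $w$ of positive integers, which we
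fix. Only finitely many monomials can occur in the fields $N_k$, and we may
suppose that the same ones occur for all $k$. Their resonance relations then
hold for $\la$. Consequently $\xi_k$ commutes with $E_\mu$ for all $\mu\in\fa$.

\subsection{Limits of polynomials}\label{lim}
Let $R_k(s)$ be the span of the functions $\Pi_k^*z^I$ with
$\pair{I}{\la}=s$. It is finite dimensional and invariant under
$\partial/\partial\tau$, whose eigenvalues on it tend to $s$. Its elements
satisfy a monic linear differential equation in $\tau$, of fixed order and with
bounded coefficients. So their supremum on $M\times\{|\tau|\leq1\}$ bounds them
on every compact set, uniformly in $k$. By Montel's theorem in the charts, we
may assume that suitable bases of $R_k(s)$ converge to a basis of a space $R(s)$
of holomorphic functions on $P$.

The only eigenvalue of $\xi$ on $R(s)$ is $s$. Hence the sum
$R=\bigoplus R(s)$ is direct, and it is a graded algebra. By the identity
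theorem, a basis of $R$ stays independent on every open set. Therefore:
\begin{equation}\label{cpt}
\parbox{0.85\textwidth}{If the $Q_k$ are polynomials of bounded degree and the
$\Pi_k^*Q_k$ converge on some open set, then they converge on $P$ to an element
of $R$.}
\end{equation}

\begin{pr}\label{rank}
There are $F_1,\ldots,F_n\in R$ with $dF_1\wedge\cdots\wedge dF_n\not\equiv0$.
\end{pr}

\begin{proof}
{\bf 1.} \emph{$R$ contains $n$ algebraically independent elements.}
Let $\chi_t$ be the monic polynomial with roots $\pair{I}{\la(t)}$, where $I$
runs over the indices with $\pair{I}{\la}\in\{\la_1,\ldots,\la_n\}$. Apply
\eqref{op} to its companion matrix. We get holomorphic families $F_t$ which span
the holomorphic solutions of $\chi_t(\partial/\partial\tau)F=0$ for small
$t\neq0$. At $t_k$ these solutions are polynomials of bounded degree, and they
include $z_1,\ldots,z_n$.

Let $\mathcal A$ be the algebra generated by these families over $\CC\{t\}$,
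enlarged by dividing by $t$ whenever the value at $t=0$ is zero. By \eqref{cpt},
the values at $t=0$ of its elements lie in $R$. Choose
$F^1,\ldots,F^n\in\mathcal A$ such that $dF^1_t\wedge\cdots\wedge dF^n_t$
vanishes to the least possible order in $t$. This order is finite. Suppose that
$Q(F_0)=0$ for a nonzero polynomial $Q$, taken of least degree. Then, say,
$(\partial_1Q)(F_0)\neq0$. Replacing $F^1$ by $Q(F)/t$ lowers the order, a
contradiction.

{\bf 2.} \emph{No holomorphic function $\theta$ on $P$ satisfies $\xi\theta=1$.}
An eigenfunction of $\xi_k$ in $R_k(\la_1)$ has a zero in $\CC^n-\{0\}$, hence a
zero on $M\times\{0\}$. In the limit we obtain an eigenfunction $u\neq0$ in
$R(\la_1)$ which has a zero. But $ue^{-\la_1\theta}$ would be a holomorphic
first integral on $M$, hence constant.

{\bf 3.} \emph{Algebraically independent elements of $R$ have independent
differentials.} (Compare \cite{Ax}, \cite{Jo} for the use of closed forms.)
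Let $\mathcal K$ be the field of meromorphic functions on $P$ killed by $\xi$,
that is, of meromorphic first integrals on $M$. Algebraically independent
elements of $\mathcal K$ have independent differentials. This is Siegel's
theorem \cite{Sie}. Its proof only applies the Schwarz lemma on a finite cover
by polydiscs which can be shrunk, and it is unchanged for flow boxes. Let
$g_1,\ldots,g_r$ be a transcendence basis of $\mathcal K$.

Choose eigenfunctions $u_j\in R$ whose eigenvalues $s_j$ form a $\QQ$-basis of
$\sum\QQ\la_i$. If $\xi$ is not semisimple on $R$, a Jordan block gives a
quotient $\theta$ of two elements of $R$ with $\xi\theta=1$. Otherwise omit
$\theta$ below. An element of $R(s)$ is a polynomial in $\theta$ whose
coefficients are meromorphic eigenfunctions. So $R$ is algebraic over
$\CC(g,u,\theta)$. It suffices to prove that the forms $dg_i$, $du_j/u_j$,
$d\theta$ are independent over the meromorphic functions.

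If not, take a relation
\begin{equation}\label{rel}
c_0\,d\theta+\sum c_j\,du_j/u_j=\sum h_i\,dg_i
\end{equation}
with as few terms on the left as possible, one of whose coefficients is $1$. It
is unique, and all the forms are invariant under translation. Hence
$c_j,h_i\in\mathcal K$, and their differentials lie in the span of the $dg_i$.
Differentiating \eqref{rel} and using minimality, we see that the $c_j$ are
constant. Evaluating on $\xi$, we see that $c_j\neq0$ for some $j\geq1$.

Let $S$ be a smooth projective model of the field $\CC(g,h)$, and let
$\pi:P\dashrightarrow S$ be the natural map. It is generically a submersion and
is defined outside codimension two. The right side of \eqref{rel} is
$\pi^*\omega$, where $\omega$ is a closed rational $1$-form on $S$. The residue
divisor $\Delta$ of $\omega$ has zero class in $H^2(S,\CC)$, and
$$\sum_{j\geq1}c_j\dv u_j=\pi^*\Delta.$$
Apply to the coefficients a $\QQ$-linear map $\phi:\CC\to\QQ$ which does not
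kill all these $c_j$. The divisor $\phi(\Delta)$ still has zero class, so it is
the residue of a closed logarithmic form $\omega'$ on $S$ \cite{We}. The closed
form $\sum\phi(c_j)\,du_j/u_j-\pi^*\omega'$ has no pole in codimension one, so it
is holomorphic. Its value on $\xi$ is the constant $\sum\phi(c_j)s_j\neq0$. As
$P$ is simply connected, its primitive contradicts {\bf 2}.
\end{proof}

We may take each $F_j$ in some $R(s)$. For $\mu\in\fa$, the holomorphic field
$\Pi_k^*E_\mu$ acts on $R_k(s)$ by the scalar $\pair{I}{\mu}$, where
$\pair{I}{\la}=s$. By Cramer's rule these fields converge outside the zeros of
$dF_1\wedge\cdots\wedge dF_n$, and by the maximum principle they converge
everywhere. We denote the limit again by $E_\mu$, and we put
$$E=E_w,\qquad N=\xi-E_\la.$$
The fields $E_\mu$ and $N$ commute, and $N$ is nilpotent on each $R(s)$. An
eigenvector of $E$ in $R$ will be called \emph{pure}, and its eigenvalue its
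\emph{weight}.

\subsection{Reduction to generic eigenvalues}\label{gen}
Call $\la$ \emph{generic} in $\fa$ if it lies in no smaller rational subspace,
and if $\la_i/\la_j$ is real only when $\mu_i/\mu_j$ is constant on $\fa$. Such
vectors are dense in $\fa$. Choose a small $\epsilon\in\fa$ with $\la+\epsilon$
generic, and perturb $\F_k$ and $\F$ by $E_\epsilon$. By Lemma \ref{pert} we get
a convergent sequence of standard flows, with fields $\xi_k+E_\epsilon$. In the
charts along $M\times\{0\}$ the functions of \S\ref{lim} are unchanged, so
Proposition \ref{rank} remains true. In \S\S 4--6 we use only the sequence and
this proposition. \emph{We therefore assume there that $\la$ is generic}, and we
remove the perturbation in the proof of Theorem A.

\section{Orders of vanishing}

For $p\in P$ and $F\in R$, let $\ord_pF$ be the order of vanishing of $F$ in a
chart. It is constant along the leaves. It defines a filtration of $R$, the
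\emph{filtration at $p$}. The \emph{leading form} of $F$ is the lowest term of
its Taylor series. Let $\Theta$ be a combination of $N$ and the $E_\mu$. If $p'$
is reached from $p$ in unit time along a lift of $\Theta$, then
\begin{equation}\label{move}
\ord_{p'}F=\ord_p(e^\Theta F).
\end{equation}

\begin{lm}\label{key}
Let $p\in P$, and work in a chart at $p$.
\begin{enumerate}
\item A holomorphic field which preserves $R$ preserves the filtration at $p$
if and only if it vanishes at $p$.
\item A germ of biholomorphism fixing $p$ and all elements of $R$ has finite
order.
\item If $q$ is close to $p$ and $\ord_qF\geq\ord_pF$ for all $F\in R$, then
$q=p$.
\item Suppose $E(p)\neq0$, and let $q$ be close to $p$ in a slice transverse to
$E$. If $\ord_qF\geq\ord_pF$ for all pure $F$, then $q=p$.
\end{enumerate}
\end{lm}

\begin{proof}
Let $J$ be the Jacobian of $F_1,\ldots,F_n$. The fields
$J\,\partial/\partial F_i$ are holomorphic. By induction on the degree, a nonzero
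polynomial $Q$ satisfies
$$\ord_pQ(F_1,\ldots,F_n)\leq(1+\ord_pJ)\deg Q.$$
So for $\deg Q\leq d$ the leading forms span a space of dimension at least
$d^n/n!$, and they have degree $O(d)$. A polynomial killed by a given nonzero
polynomial vector field is determined by its restriction to a hyperplane which
is somewhere transverse to the field. Such polynomials of degree $O(d)$ span
$O(d^{n-1})$ dimensions. Hence \emph{no nonzero polynomial vector field kills
all the leading forms}.

(1) If $U$ preserves the filtration, the constant field $U(p)$ kills the leading
forms. The converse is clear.

(2) The differential of the germ lies in the algebraic group fixing all leading
forms. The Lie algebra of this group is zero, so the group is finite. If a germ
tangent to the identity fixed $R$ and were not the identity, its first nonlinear
term would be a vector field killing the leading forms.

(3) Otherwise there are such points $q_i\neq p$ tending to $p$ in a direction
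$e$. If $\ord_pF=d\geq1$, all derivatives of $F$ of order $d-1$ vanish at $p$
and at $q_i$. Hence $\partial_e$ kills the leading form of $F$.

(4) In the same way, the leading forms of pure functions would be killed by
$\partial_e$, and they are also killed by $E(p)$. The pure functions $Q(F)$ of a
given weight with $\deg Q\leq d$ would then span $O(d^{n-2})$ dimensions. As
there are only $O(d)$ weights, this contradicts the count above.
\end{proof}

The next two lemmas compare $\F$ with the flows $\F_k$. We use the following
remark. Let $g_k$ be holomorphic maps on a ball in a chart which preserve $\Pi_k$
and converge to a map $g$ fixing the center. Then $g$ fixes $R$, so $g^J=1$ for
some $J$ by Lemma \ref{key}(2). Near a point where $F_1,\ldots,F_n$ are
coordinates, their approximations are injective on a fixed neighborhood.
Therefore
\begin{equation}\label{per}
g_k^J=1\quad\text{near the center, for all large }k.
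\end{equation}

\begin{lm}\label{noclosed}
If $T_i\to\infty$ and $x(T_i)\to x$, then $|\tau(x,T_i)|\to\infty$. In
particular, no leaf of $P$ is compact, and no half-leaf is bounded.
\end{lm}

\begin{proof}
Suppose first that a leaf is compact. Apply \eqref{per} to the return maps along
it. We get compact leaves in the cone of $\F_k$, which is impossible.

Now suppose that $p_i=(x(T_i),\tau(x,T_i))$ tends to a point $p$ along a
subsequence. All $p_i$ have the same filtration as $(x,0)$, and
$\ord_p\geq\ord_{p_i}$ by semicontinuity. Since $p$ is a translate of $(x,0)$,
the two filtrations have the same dimensions on each finite sum of spaces
$R(s)$. So they are equal. By Lemma \ref{key}(3), the $p_i$ eventually lie in
the plaque of $p$, and the leaf is compact. This is a contradiction. Finally,
the closure of a bounded half-leaf would contain a recurrent point of $\hat X$.
\end{proof}

\begin{lm}\label{lin}
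Let $U_k$ be the pull-backs by $\Pi_k$ of holomorphic fields on $\CC^n$ whose
flows have period $2\pi i$. Suppose that $U_k\to U$ and $U(p)=0$. Then there are
coordinates $h_k\to h$ near $p$, with $h(p)=0$, in which $U_k$ is the linear
part of $U$. In particular, $U_k$ has zeros tending to $p$.
\end{lm}

\begin{proof}
This is Bochner's averaging \cite{Bo}. By \eqref{per}, the local flows have a
common period $2\pi iJ$. In a chart centered at $p$, let $A$ be the linear part
of $U$ and put
$$h_k=\frac1{2\pi J}\int_0^{2\pi J}e^{-iuA}\circ\exp(iuU_k)\,du.$$
These maps carry $U_k$ to $A$, and their limit is tangent to the identity.
\end{proof}

\begin{lm}\label{zero}
Let $m\in\fa$ be real. Every zero of $E_m$ is a limit of zeros of
$\Pi_k^*E_m$. In particular, $E_m$ has no zero if all $m_j\neq0$.
\end{lm}

\begin{proof}
The smallest rational subspace containing $m$ contains an integer vector $m'$
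with the same vanishing coordinates. On a finite sum of spaces $R(s)$, the
operator $E_{m'}$ is a polynomial in $E_m$. By Lemma \ref{key}(1), the field
$E_{m'}$ vanishes wherever $E_m$ does. Apply Lemma \ref{lin} to $E_{m'}$.
\end{proof}

Our last tool is a variant of Furstenberg's proof of the Borel density theorem
\cite{Fu}.

\begin{lm}\label{rec}
Let $p_i\to p$, and suppose that $\ord_{p_i}F=\ord_p(e^{\Theta_i}F)$ for all
$F\in R$, where $\Theta_i=E_{\mu_i}+c_iN$. If $r_i\to\infty$, $c_i=O(r_i)$ and
$\re\mu_i/r_i\to m$, then $E_m(p)=0$.
\end{lm}

\begin{proof}
Let $L$ be a step of the filtration at $p$ in a finite sum of spaces $R(s)$.
Every limit of the spaces $e^{-\Theta_i}L$ is contained in $L$, so
$e^{-\Theta_i}L\to L$. Decompose the Pl\"ucker vector of $L$ into nonzero weight
vectors $\ell_\chi$ for $\fa$. As $N$ is nilpotent,
$$\log|e^{-\Theta_i}\ell_\chi|=-r_i\chi(m)+o(r_i).$$
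The ratios of these norms have finite nonzero limits, so all $\chi(m)$ are
equal. Thus $E_m$ preserves $L$, and Lemma \ref{key}(1) applies.
\end{proof}

\section{Complexification of the limit flow}

In this section we prove:

\begin{pr}\label{mono}
The limit flow is monotone on $M$.
\end{pr}

\subsection{The recurrent points}\label{rays}
A \emph{ray} is a maximal set $A$ of indices for which the $\la_j$ have the same
argument. The coordinate subspace $\CC^A$ is the zero set of $E_m$, where
$m=\im(\la/\la_j)\in\fa$ and $j\in A$. So it is invariant under $\xi_k$, and
$\Pi_k^{-1}(\CC^A-\{0\})=Z_{A,k}\times\CC$ with $Z_{A,k}\subset M$ compact and
connected. We may assume that $Z_{A,k}$ has a Hausdorff limit $Z_A$. It is
compact, connected and invariant.

Every recurrent point $x$ of $X$ lies in some $Z_A$. Indeed, let $x(T_i)\to x$
and put $\tau_i=\tau(x,T_i)$. By Lemma \ref{noclosed} we may assume that
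$|\tau_i|\to\infty$ and $\tau_i/|\tau_i|\to e$. By \eqref{move}, Lemma \ref{rec}
applies to $p_i=(x(T_i),0)$ and $\Theta_i=-\tau_i\xi$. So $E_m$ vanishes at
$(x,0)$ for $m=\re(e\la)$. By Lemma \ref{zero}, the set $A=\{j\mid m_j=0\}$ is
nonempty, hence a ray, and $x\in Z_A$.

\subsection{The flow on $Z_A$}
Fix a ray $A$. Since $\la$ is generic, there is a number $c$ with $\re c>0$ such
that $\la_j=cw_j$ for $j\in A$. The field $E_{\la-cw}$ vanishes over $Z_A$, so
$\xi=cE+N$ there. Recall that $E$ has no zero, by Lemma \ref{zero}. Let
$Y\subset Z_A$ be the compact invariant set over which $N$ vanishes.

\begin{lm}\label{homo}
Every orbit in $Y$ is closed. The imaginary part of its displacement over a
period is nonzero, and its sign is locally constant on $Y$. Every other orbit in
$Z_A$ converges in both directions to one and the same orbit of $Y$.
\end{lm}

\begin{proof}
{\bf 1.} \emph{An invariant curve.}
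Let $x\in Z_A$. By Lemma \ref{noclosed}, there are $T_i\to\infty$ such that
$\tau_i=\tau(x,T_i)\to\infty$ and $x(T_i)\to p\in Z_A$. Take a chart $(y,\eta)$
centered at $(p,0)$ in which
$$E=\partial/\partial\eta,\qquad N=\bar N(y)+a(y)\,\partial/\partial\eta.$$
The order of a pure function depends only on $y$. Let $y_i$ be the $y$-coordinate
of $(x(T_i),0)$. As $E_{\la-cw}$ preserves the filtrations over $Z_A$, formula
\eqref{move} gives
$$\ord_{y_i}(e^{\tau_iN}F)=\ord_{(x,0)}F\qquad\text{for all pure }F.$$
Let $\mathcal S$ be the set of $(\tau,y)$ such that
$\ord_y(e^{\tau N}F)\geq\ord_{(x,0)}F$ for all pure $F$. By \eqref{move} and
Lemma \ref{key}(4), near $(\tau_i,y_i)$ it is the graph of the solution of
$dy/d\tau=-\bar N(y)$.

The equations of $\mathcal S$ are polynomial in $\tau$, so
$\mathcal S\cup\{\tau=\infty\}$ is analytic. One of its local components at
$(\infty,0)$ contains infinitely many of the points $(\tau_i,y_i)$. This
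component is a curve, which we parametrize by $\tau=\sigma^{-\ell}$,
$y=y(\sigma)$. The equation $dy/d\tau=-\bar N(y)$ holds along it, and letting
$\sigma\to0$ gives $\bar N(0)=0$. So $N-a(0)E$ preserves the filtration at
$(p,0)$, and so does its semisimple part $-a(0)E$. By Lemma \ref{key}(1),
$a(0)=0$. Thus $p\in Y$.

It follows that $\xi$ is transverse to $D=\{\eta=0\}$, which is therefore a
local transversal for $\F$ at $p$. The surface $\{(y(\sigma),\eta)\}$ is swept
out by $E$ and $N$ from points over $Z_A$. Hence $E_{\la-cw}$ vanishes on it, and
$\xi=cE+N$ is tangent to it. We conclude that, at times close to $T_i$, the orbit
of $x$ meets $D$ at points $y(\sigma)$ with $\sigma\to0$.

If $x\in Y$, then $\bar N(y_i)=0$, so $y(\sigma)$ is constant and the orbit of
$x$ is closed.

{\bf 2.} \emph{The return map.}
Let $p\in Y$, and let $\kappa$ be the displacement over a period. It is nonzero
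by Lemma \ref{noclosed}. The operators $e^{\kappa\xi}$, $N$ and $E_{\la-cw}$
preserve the filtration at $(p,0)$, hence so does $e^{\kappa cE}$. If
$e^{\kappa c}$ were not a root of unity, $E$ would preserve it too, contrary to
$E\neq0$. So $\kappa\in(2\pi i/c)\QQ$, and $\im\kappa\neq0$.

Going several times around the orbit, we may assume that $e^{\kappa c}=1$. Let
$g$ be the holonomy from $(p,0)$ to $(p,\kappa)$, followed by translation by
$-\kappa$. The field $\xi-cE$ vanishes at $(p,0)$. The germs $g$ and
$\exp(-\kappa(\xi-cE))$ commute, and both act on $R$ as $e^{-\kappa\xi}$. By
Lemma \ref{key}(2), after passing to a further multiple,
\begin{equation}\label{ret}
g=\exp(-\kappa(\xi-cE)).
\end{equation}
In particular, nearby orbits of $Y$ close up with the same displacement $\kappa$.
So the sign is locally constant.

{\bf 3.} \emph{The two ends of an orbit.}
Let $x\in Z_A-Y$, with $p$ and $y(\sigma)$ as in {\bf 1}. The field $\xi-cE$
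projects to a transverse holomorphic field $U$ on $M$, and its complex flow acts
on the set of leaves of $\F$. By \eqref{ret}, an iterate of the return map on $D$
is $\exp(-\kappa U)$. Hence $\kappa\ZZ$ fixes the leaf of $x$.

The curve $y(\sigma)$ is invariant under $U$. In its parameter $\tau$ we have
$U\tau=-c/(c+a)$, which tends to $-1$ as $\tau\to\infty$. Start from a point of
the leaf of $x$ on this curve, with $|\tau|$ large. For a large integer $j$,
follow $U$ for the total time $j\kappa$, along a path of complex times on which
$|\tau|$ stays large. We reach another point of the leaf of $x$, with $\tau$ far
out in a narrow sector around the direction $-\kappa$. Its iterates under
$\exp(\kappa U)$ stay on the curve and tend to $p$. So the backward orbit of $x$
converges to the orbit of $p$. Using the time $-j\kappa$, we get the same for the
forward orbit.
\end{proof}

\begin{lm}\label{top}
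Let $Y^+$ and $Y^-$ be disjoint closed invariant sets for a flow on a compact
connected metric space. If every orbit closure meets exactly one of them, then
one of them is empty.
\end{lm}

\begin{proof}
Otherwise Zorn's lemma gives a minimal compact connected invariant set $K$ which
meets both. Let $K^\pm_j$ be the set of points of $K$ whose orbits stay at
distance at least $1/j$ from $Y^\mp$. These sets are closed and invariant, and
they cover $K$. By Baire's theorem one of them, say $K_j^+$, has nonempty
interior $O$ in $K$. Let $K'$ be a component of $K-O$ which meets $Y^-$. It is
invariant. Since $K$ is a continuum, $K'$ meets $\partial O\subset K_j^+$. The
orbit closure of a point of this intersection lies in $K'$ and misses $Y^-$, so
it meets $Y^+$. This contradicts the minimality of $K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mono}]
Split $Y$ according to the sign in Lemma \ref{homo}. By Lemma \ref{top} only one
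sign occurs. Every ergodic measure on $Z_A$ is carried by an orbit of $Y$, so
$\F$ is monotone on $Z_A$. By openness, $\F_k$ is monotone on $Z_{A,k}$ with the
same sign for large $k$. But $\F_k$ is monotone on all of $M$, by Lemma
\ref{std}. Hence the sign does not depend on $A$. By \S\ref{rays}, every ergodic
measure on $M$ is carried by some $Z_A$, and the proposition follows.
\end{proof}

\section{Identification of the leaf space}

By Proposition \ref{mono} we may change the time so that $W=M\times\RR$ meets
every leaf of $P$ once and transversally. The same then holds for $\F_k$ when $k$
is large. So $W$ is a complex manifold, and it is the limit of complex manifolds
$W_k$ which $\Pi_k$ identifies with $\CC^n-\{0\}$.

\subsection{The action of $\CC^*$}
Put $\bar w=\max w_j$.

\begin{lm}\label{act}
The field $E$ generates a proper action of $\CC^*$ on $W$ with compact quotient.
Its isotropy groups have order at most $\bar w$.
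\end{lm}

\begin{proof}
The flow of $E$ is complete and has period $2\pi i$, being a limit of such flows.
Its real part projects to a flow on $M$. Take an ergodic measure for this flow,
and let $\delta\in\RR$ be the mean speed in the factor $\RR$. A typical point
returns near itself at times $T_i\to\infty$, with displacements $\tau_i$ such
that $\tau_i/T_i\to\delta$. Lemma \ref{rec}, with $\Theta_i=T_iE-\tau_i\xi$, shows
that $E_m$ has a zero for $m=w-\delta\re\la$. By Lemma \ref{zero}, $\delta>0$. So
the real flow of $E$ moves through the factor $\RR$ at a uniformly positive mean
speed. It is therefore proper, with compact quotient.

If a finite subgroup of $\CC^*$ fixes a point of $W$, averaging a chart as in
Lemma \ref{lin} shows that it fixes a point of $W_k$ for large $k$. Its order
then divides some $w_j$.
\end{proof}

\subsection{A vector field of lowest weight}
The span of the fields $\partial/\partial z_j$ with $w_j=\bar w$ is invariant
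under bracket with $\xi_k$. Choose an eigenvector $V_k$, normalized to have
supremum norm $1$ on $M\times[-1,1]$. Its eigenvalue is bounded, so $V_k$ is
bounded on compact sets. We may assume that $V_k\to V\neq0$. The field $V$
preserves $R$ by \eqref{cpt}, and it lowers weights by $\bar w$. So it is locally
nilpotent on $R$.

\begin{lm}\label{sink}
The field $E-\bar wV$ has a zero on $W$.
\end{lm}

\begin{proof}
If the kernel of $V$ on $R$ consisted of constants, $R$ would be a polynomial
ring in one variable, contrary to Proposition \ref{rank}. So $V$ kills a pure
function $F_0\neq0$ of positive weight. Taking powers, we may suppose that
$F_0,F_1,\ldots,F_n$ have the same weight $d$. Write $F$ for this vector of
functions. Choose a point $x\in W$ where $F_0$, $V$ and
$dF_1\wedge\cdots\wedge dF_n$ do not vanish.

For a $\CC^*$-invariant metric on $W$ we have $|V|\leq C|F_0|^{-\bar w/d}$. The
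metric is complete and $F_0$ is constant along $V$. So the orbit
$x(s)=\exp(sV)x$ is defined for all $s\in\CC$. The vector $F(x(s))$ is a
nonconstant polynomial in $s$. The pull-back of $dF_1\wedge\cdots\wedge dF_n$ by
$\exp(sV)$, evaluated at $x$, is also a polynomial in $s$. Hence this form is
nonzero at $x(s)$ for large $|s|$.

By Lemma \ref{act} there are $s_i\to\infty$ and $a_i\in\CC^*$ such that
$y_i=a_i\cdot x(s_i)$ tends to a point $p$, inside a slice transverse to $E$.
Consider the pairs $(s,y)$, with $y$ in the slice, such that
$F(y)\wedge F(x(s))=0$. Near $(s_i,y_i)$ they form a smooth curve, namely the
graph of the projection of $a_i\cdot x(s)$ to the slice. The equations are
polynomial in $s$. As in the proof of Lemma \ref{homo}, we obtain a branch
$s=\sigma^{-\ell}$, $y=y(\sigma)$ through $(\infty,p)$ which contains infinitely
many of these points.

On an open set of parameters, $y(\sigma)=a(\sigma)\cdot x(\sigma^{-\ell})$ with
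$a(\sigma)^d=F_0(y(\sigma))/F_0(x)$. After a ramified change of parameter, $a$ is
holomorphic near $0$, and the identity holds on a punctured disc. Dividing by a
unit, we obtain a holomorphic arc in $W$ with
\begin{equation}\label{arc}
y(0)=p',\qquad y(\sigma)=\sigma^\alpha\cdot x(\sigma^{-\ell}),
\end{equation}
where $p'$ lies in the orbit of $p$. Here $\alpha>0$, because $F(x(s))$ is
unbounded.

Replacing $\sigma$ by $e^{2\pi i/\ell}\sigma$ shows that $e^{2\pi i\alpha/\ell}$
fixes $p'$. By Lemma \ref{act}, $\alpha/\ell\geq1/\bar w$. On the other hand,
$a_*V=a^{\bar w}V$ for $a\in\CC^*$, so differentiation of \eqref{arc} gives
$$\ell\,V(y(\sigma))=\sigma^{\ell-\alpha\bar w}
\big(\alpha E(y(\sigma))-\sigma y'(\sigma)\big).$$
The left side is holomorphic and $E(p')\neq0$, so $\ell\geq\alpha\bar w$. Thus
$\ell=\alpha\bar w$, and $\bar wV(p')=E(p')$.
\end{proof}

\begin{pr}\label{iso}
There are polynomial automorphisms $H_k$ of $\CC^n$, preserving $E_w$, such that
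the maps $H_k\circ\Pi_k$ converge to a biholomorphism $W\to\CC^n-\{0\}$.
\end{pr}

\begin{proof}
On $\CC^n$ the field $V_k$ is a constant vector $v_k$, and $E_w-\bar wV_k$ is the
translate of $E_w$ with center $v_k$. Apply Lemma \ref{lin} at a zero $p$ of
$E-\bar wV$. The linear part has the eigenvalues $w_j$, and we choose the
coordinates so that it equals $E_w$. Comparing Taylor series at $v_k$, we find
that $h_k=H_k(\Pi_k-v_k)$, where $H_k$ is a polynomial map preserving $E_w$ with
invertible linear part. Such a map is triangular with respect to the weights. So
it is an automorphism, of bounded degree and with constant Jacobian.

By \eqref{cpt}, the $h_k$ converge on all of $W$. Hence the maps
$H_k\circ\Pi_k=e^{V_k}h_k$ converge too, say to $z:W\to\CC^n$. They have the same
Jacobians as the $h_k$. These Jacobians have no zeros, and their limit is nonzero
at $p$. By Hurwitz's theorem, $z$ is a local biholomorphism. It sends $E$ to
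$E_w$, so it omits $0$. It induces a local diffeomorphism between the orbit
spaces of the real flows. The first is a closed manifold by Lemma \ref{act}, and
the second is $S^{2n-1}$. Therefore $z$ is bijective.
\end{proof}

\subsection*{Proof of Theorem A}
We first show, in the situation of \S 3, that \emph{$\F_0$ is of Poincar\'e type
if $\la^k$ has a bounded subsequence}. Let $\xi'_k=\xi_k+E_\epsilon$ be the
perturbed fields of \S\ref{gen}, and apply Proposition \ref{iso} to the perturbed
sequence. The fields $H_{k*}\xi'_k$ and $H_{k*}E_\epsilon$ converge on
$\CC^n-\{0\}$, and they lie in the finite dimensional space of fields commuting
with $E_w$. Hence $H_{k*}\xi'_k$ and $H_{k*}\xi_k$ converge in this space, to
fields with eigenvalues $\la+\epsilon$ and $\la$. Both limits are Poincar\'e
fields by \S\ref{fields}. So the perturbation of $\F_0$ is standard. By Lemma
\ref{pert}, applied to $-E_\epsilon$, the flow $\F_0$ is standard as well. By
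Lemma \ref{std} it is of Poincar\'e type.

Let $\mathcal U\subset B$ be the set of $t$ for which $\F_t$ is of Poincar\'e
type. By Theorem \ref{haef}, it is open, and the symmetric functions of the
eigenvalues, normalized by $\sum\la_j=1$, are holomorphic on it. To prove that
$\mathcal U=B$, we may assume that $B$ is a disc. By what we have just shown,
$\max|\la_j|\to\infty$ at every boundary point of $\mathcal U$. With Lemma
\ref{eig}, this gives $1/(\la_1\cdots\la_n)\to0$ there. Extended by zero, this
function is continuous on $B$, hence holomorphic by Rad\'o's theorem. So
$B-\mathcal U$ is discrete.

Suppose that $0\in B-\mathcal U$. The functions $1/\la_j$ are bounded near $0$.
After a ramified base change, the $\la_j(t)$ are therefore meromorphic at $0$.
For small $t\neq0$, no ratio $\la_i(t)/\la_j(t)$ is a negative real number. So
these ratios have neither a zero nor a pole at $0$. By the open mapping theorem,
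their values at $0$ are not negative real numbers either.

Put $\mu_j=\lim\la_j(t)/\la_1(t)\neq0$. Since $\sum\la_j(t)=1$ and
$\la_1(t)\to\infty$, we have $\sum\mu_j=0$. But the $\mu_j$ lie in a closed
half-plane bounded by a line through $0$. So they all lie on this line, and two
of them have a negative ratio. This contradiction shows that $\mathcal U=B$, and
Theorem A is proved. \hfill$\Box$

\end{document}
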